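# The Bär–Hijazi–Lott invariant of every spin two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the infimum of the normalized first positive Dirac eigenvalue in every conformal class on the two-torus, for every spin structure. For the trivial spin structure this proves a conjecture of Karpukhin, Métras and Polterovich. For the other spin structures, the squared infimum is $4\pi$ times the arrival time of a Hele-Shaw flow on the dual torus. We decide exactly when the infimum is attained, and prove Ammann's conjecture on unduloid minimizers.

## 1. Introduction

Let $T=\mathbb C/\Gamma$. Put $k\cdot z=\operatorname{Re}(k\bar z)$, $\Gamma^*=\{\kappa:\kappa\cdot\Gamma\subset2\pi\mathbb Z\}$ and $E=\mathbb C/\Gamma^*$. The areas satisfy $|T||E|=4\pi^2$.

A *spinor of type* $k\in E$ is a map $\psi:\mathbb C\to\mathbb C^2$ with $\psi(z+\gamma)=e^{ik\cdot\gamma}\psi(z)$ for $\gamma\in\Gamma$. The four points with $2k=0$ are the spin structures, and $k=0$ is the trivial one. Other values of $k$ are twists by flat line bundles.

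Let $D\psi=2(\partial\psi_2,-\bar\partial\psi_1)$. For smooth $U>0$ on $T$, the Dirac eigenvalue equation of the metric $U^2|dz|^2$ is $D\psi=\lambda U\psi$. Write $\lambda_1(U,k)$ for the first positive eigenvalue, and set
$$W(U)=\int_TU^2,\qquad \Lambda(k)=\inf_U\lambda_1(U,k)\,W(U)^{1/2}.$$
For a spin structure, $\Lambda$ is the Bär–Hijazi–Lott invariant, the spinorial analogue of the Yamabe constant. A *minimizer* is a smooth $U>0$ attaining the infimum.

### Previous results

Bär [B] proved that the invariant of the sphere is $2\sqrt\pi$. Every closed spin surface satisfies $\Lambda\le2\sqrt\pi$ [AGHM]. It is not known in general when the inequality is strict; see Martynyuk [M], who also treats higher eigenvalues.

Ammann [A] proved that strict inequality gives a minimizer, which corresponds to a periodic surface of constant mean curvature. For nontrivial spin structures on tori, he conjectured that these surfaces are cylinders in one range of conformal classes and unduloids in a range of rectangular classes. Ammann and Humbert [AH] studied the supremum of $\Lambda$ over conformal classes.

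The best exact result on tori that I know is due to Karpukhin, Métras and Polterovich [KMP]. They proved that the flat metric minimizes when it has $\lambda_1^2W<2\pi$. Write the modulus of $T$ as $a+ib$ in the standard fundamental domain. For the trivial spin structure their condition is $b>2\pi$, and they conjectured the value of $\Lambda(0)$ for all $b$.

### New results

Let $g$ be the Green function of $E$, normalized by
$$\partial\bar\partial g=1-|E|\delta_0,\qquad \min g=0,$$
where $\partial\bar\partial=\Delta/4$. For $0<t<1$, let $v_t\ge0$ be the solution of the obstacle problem
$$\partial\bar\partial v_t=\mathbf 1_{\Omega_t}-t|E|\delta_0,\qquad \Omega_t=\{v_t>0\}.\tag{1}$$
The domains $\Omega_t$ have area $t|E|$. They form the Hele-Shaw flow on $E$ with source at $0$. The *arrival time* of $k$ is
$$t_k=\inf\big(\{t<1:k\in\Omega_t\}\cup\{1\}\big).$$

**Theorem A.** *For every torus and every $k\ne0$,*
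$$\Lambda(k)^2=4\pi t_k .$$
*Moreover, $\Lambda(k)=2\sqrt\pi$ if and only if $k$ is a minimum point of $g$. A minimizer exists if and only if $k$ is not such a point.*

**Theorem B** (the conjecture of [KMP]). *For the trivial spin structure,*
$$\Lambda(0)=\min\{2\pi/\sqrt b,\;2\sqrt\pi\}.$$
*If $b\ge\pi$, the minimizers are exactly the flat metrics. If $b<\pi$, there is no minimizer.*

**Theorem C.** *Let $2r_0$ be the length of a shortest nonzero vector of $\Gamma^*$.*

1. *Let $r=\operatorname{dist}_E(k,0)>0$. If $r\le r_0$, the minimizers are exactly the flat metrics. If $r>r_0$, flat metrics do not minimize.*
2. *On a non-square rectangular torus, take the spin structure that is antiperiodic only along the shorter side. Minimizers exist, and each corresponds to an unduloid.*
3. *On a rectangular torus with the doubly antiperiodic spin structure, $\Lambda=2\sqrt\pi$ and there is no minimizer.*

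Part 2 is Ammann's unduloid conjecture. Part 3 shows that the strict Aubin-type inequality can fail even when the Dirac operator is invertible.

### Method and credits

The starting point is the idea that Heller, Heller and Ndiaye [HHN], building on [FLPP], used for constrained Willmore tori. Parallel sections of an associated family of flat connections, with different spectral parameters and the same monodromy, give independent solutions of one Dirac equation. The Plücker estimate therefore restricts the spectral curve at low energy.

Here this idea shows that one half of the spectral curve of a minimizer, projected to $E$, omits the point $k$. A maximum principle then identifies that half with a Hele-Shaw domain. Conversely, we construct an optimal metric from each Hele-Shaw domain.

The spectral curve is Hitchin's [H]. The converse construction combines Baker–Akhiezer functions (see [T]), half-differentials on doubles [F], and the Schottky double of a quadrature domain [G]. Schmidt [Sc] studied the minimization of $\int U^2$ over spectral curves, under different constraints, in connection with the Willmore problem. We use none of his results.

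**Notation.** The mean over $T$ is $\langle\cdot\rangle$, and $(\cdot,\cdot)$ is the Hermitian product. Every character of $\Gamma$ has the form
$$h_\gamma=e^{i(\alpha\gamma+\beta\bar\gamma)/2},\tag{2}$$
with $(\alpha,\beta)$ determined modulo $(\bar\kappa,\kappa)$, $\kappa\in\Gamma^*$. Thus $\beta\in E$ and $w=\bar\beta-\alpha\in\mathbb C$ are well defined. The character is unitary exactly when $w=0$, and it then has type $\beta$.

## 2. The variational problem

Let $D\varphi=U\varphi$. Put $\rho=|\varphi|^2$ and $Q=\bar\varphi_2\partial\varphi_1-\varphi_1\partial\bar\varphi_2$. Direct differentiation gives
$$\rho\,\partial\varphi_1=\varphi_1\partial\rho+Q\varphi_2,\qquad \rho\,\bar\partial\varphi_2=\varphi_2\bar\partial\rho-\bar Q\varphi_1,\tag{3}$$
$$2\bar\partial Q=U\partial\rho-\rho\,\partial U,\qquad \Delta\log\rho=\frac{4|Q|^2}{\rho^2}-U^2\quad(\rho>0).\tag{4}$$

We need the simplest case of the Plücker estimate of [FLPP].

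**Lemma 1.** *Let $U\ge0$ be smooth. If a nonzero solution of $D\varphi=U\varphi$ of type $k$ has a zero, then $W(U)\ge4\pi$. The inequality is strict if $U>0$.*

*Proof.* By (4), $\log\rho$ is locally a subharmonic function plus a smooth one, and $\Delta\log\rho+U^2$ is a nonnegative measure on $T$ of mass $W(U)$. At a zero $z_0$ we have $\rho=O(|z-z_0|^2)$, so this measure has an atom of mass at least $4\pi$.

If $W(U)=4\pi$, then $Q\equiv0$. When $U>0$, (4) then makes $\rho/U$ constant, which is impossible. ∎

For $\varphi\in W^{1,4/3}$ of type $k$ with $D\varphi\ne0$, set
$$\mathcal F(\varphi)=\frac{\int_T(D\varphi,\varphi)}{\|D\varphi\|_{4/3}^2}.$$
For spin structures, parts (a)–(c) below are due to Ammann [A]. We also need the twisted case.

**Lemma 2.**

(a) *$1/\Lambda(k)=\sup\mathcal F$.*

(b) *If $U$ is a minimizer, scaled so that $\lambda_1(U,k)=1$, then $\mathcal F$ has a maximizer $\psi$ with $D\psi=U\psi$ and $|\psi|^2=U$.*

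(c) *If $\Lambda(k)^2<4\pi$, a minimizer exists.*

(d) *$\Lambda(k)$ is continuous in $k\neq0$, and $\Lambda(0)$ is continuous in $\Gamma$.*

*Proof.* The spectral theorem and Hölder's inequality give
$$\frac1{\lambda_1(U,k)}=\sup_\varphi\frac{\int(D\varphi,\varphi)}{\int U^{-1}|D\varphi|^2},\qquad \|D\varphi\|_{4/3}^2\le\|U\|_2\int U^{-1}|D\varphi|^2 .$$
Equality in Hölder's inequality means that $|D\varphi|^2$ is proportional to $U^3$. For smooth $\varphi$, it is approached by $U=(|D\varphi|^2+\delta)^{1/3}$ as $\delta\to0$. This proves (a). The equality case, applied to a first eigenspinor, proves (b).

For (d), identify the spinors with periodic spinors on a fixed torus. Then $D$ changes by a small constant-coefficient operator of order at most one. Continuity of $\sup\mathcal F$ follows from $W^{1,4/3}\subset L^4$ and the estimate $\|\varphi\|_{W^{1,4/3}}\le C\|D\varphi\|_{4/3}$. For $k=0$, it suffices to use spinors of mean zero.

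For (c) with $k=0$ we cite [A]. Let $k\ne0$ and $\mu=1/\Lambda(k)>\mu_0=(4\pi)^{-1/2}$. Ekeland's principle gives a maximizing sequence $\varphi_n$ such that $f_n=D\varphi_n$ satisfies
$$\|f_n\|_{4/3}=1,\qquad \varphi_n-\mu|f_n|^{-2/3}f_n\to0\ \text{ in }L^4 .$$
Along a subsequence, $\varphi_n\to\varphi$ weakly in $W^{1,4/3}$, strongly in $L^2$, and almost everywhere. Passing to a further subsequence, $f_n\to f=D\varphi$ almost everywhere.

By Bär's theorem, part (a) for the sphere, and conformal invariance, $\mathcal F\le\mu_0$ on spinors supported in a disc. Choose smooth $\chi_j$ supported in discs with $\sum\chi_j^2=1$. For $\eta_n=\varphi_n-\varphi$ we get
$$\int(D\eta_n,\eta_n)\le\mu_0\sum_j\|\chi_jD\eta_n\|_{4/3}^2+o(1)\le\mu_0\|D\eta_n\|_{4/3}^2+o(1).$$
The last step is the reverse Minkowski inequality in $L^{2/3}$.

With $x=\int|f|^{4/3}$, the Brezis–Lieb lemma now gives $\mu\le\mu x^{3/2}+\mu_0(1-x)^{3/2}$. Hence $x=1$. A multiple $\psi$ of $\varphi$ therefore satisfies $D\psi=|\psi|^2\psi$ and $\int|\psi|^4=\Lambda(k)^2$. Weak $L^4$ solutions of this equation on a planar domain are smooth [W]. By Lemma 1, $\psi$ has no zero, so $U=|\psi|^2$ is a minimizer. ∎

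## 3. The Hele-Shaw flow

We recall standard facts about (1); see [GR]. The solution exists, is unique, and is $C^1$ away from $0$. It is the least $v\ge0$ with $\partial\bar\partial v\le1-t|E|\delta_0$.

Hence $v_t$ is even, increases with $t$, and satisfies $v_t\le tg$. By the maximum principle, $\Omega_t$ is connected. If $t|E|=\pi r^2$ with $r\le r_0$, then $\Omega_t$ is the disc of radius $r$, and on it
$$v_t=|k|^2-r^2-r^2\log(|k|^2/r^2).$$

The function $g$ has at most five critical points [LW]. We put $v_1=g$ and $\Omega_1=\{g>0\}$, so that (1) also holds for $t=1$.

For $t<1$, the locally defined function $\bar k-\partial v_t$ is holomorphic in $\Omega_t\setminus\{0\}$ and has continuous boundary values $\bar k$. Sakai's theorem on such Schwarz functions [Sa, Theorem 5.2] says that near each boundary point one of the following holds:

- the boundary is a regular analytic arc, with $\Omega_t$ on one side;
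- the complement of $\Omega_t$ is contained in a regular analytic arc (we include isolated points here);
- the complement is the thin region between two distinct tangent analytic arcs;
- the boundary is an analytic arc with a cusp pointing into $\Omega_t$.

In every case, $\Omega_t$ contains a disc with the given point on its boundary.

**Lemma 3.** *Let $k\ne0$.*

(a) *$t_k>0$, and $t_k=1$ if and only if $g(k)=0$.*

(b) *$\overline{\Omega_t}\subset\Omega_{t'}$ for $t<t'\le1$. In particular, $k\in\overline{\Omega_t}$ implies $t_k\le t$.*

(c) *If $t_k<1$, then $k\in\partial\Omega_{t_k}$.*

*Proof.* The function $v_t-tg$ vanishes at the zeros of $g$. Moreover, $\partial\bar\partial(v_t-tg)=\mathbf 1_{\Omega_t}-t$ depends continuously on $t\in(0,1]$ in $L^2$. So $v_t-tg$ depends continuously on $t$ in $C^0(E)$. Together with $v_t\le tg$ and the description for small $t$, this gives (a).

The nonnegative function $v_{t'}-v_t$ is superharmonic on $\Omega_t$ and has a pole, so it is positive there. A zero on $\partial\Omega_t$ would be a critical point, contrary to Hopf's lemma. This proves (b).

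For (c), continuity gives $v_{t_k}(k)=0$. For $t>t_k$ and small $r$, the function $v_t-|\cdot-k|^2$ is harmonic on $\Omega_t\cap B_r(k)$, positive at $k$, and nonpositive on $\partial\Omega_t$. Hence $\max_{\partial B_r(k)}v_t\ge r^2$. Now let $t\downarrow t_k$. ∎

## 4. From a Hele-Shaw domain to a metric

**Proposition 4.** *For $0<t<1$ there is a smooth $U>0$ with $W(U)=4\pi t$ such that $D\psi=U\psi$ has a nonzero solution of type $k$ for every $k\in\partial\Omega_t$.*

*Proof.* Put $c=t|E|/\pi$.

**The curve.** Let $X$ be the interior of $\overline{\Omega_t}$. By Sakai's theorem, $X\setminus\Omega_t$ has measure zero and $X$ is bounded by finitely many analytic arcs. So $X$ is conformally the interior of a compact bordered Riemann surface $\bar X$.

Let $\beta:X\to E$ be the inclusion, and put $w=\partial v_t$ and $\alpha=\bar\beta-w$. By (1) and Weyl's lemma, $\alpha$ is locally holomorphic except at $P_+=0$, where $\alpha=c/\beta+O(\beta)$.

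Let $Y$ be the Schottky double of $\bar X$, with reflection $\tau$, and let $P_-=\tau P_+$. Since $w\to0$ at $\partial X$, the imaginary parts of $\alpha+\beta$ and $i(\alpha-\beta)$ tend to zero there. By Schwarz reflection, $(\alpha,\beta)$ extends to $Y\setminus\{P_\pm\}$ with $\alpha\circ\tau=\bar\beta$. The functions $h_\gamma$ in (2) are single-valued and holomorphic there. The symmetry $k\mapsto-k$ extends to a holomorphic involution $\sigma$ of $Y$.

Near $P_\pm$ we use the branches of $(\alpha,\beta)$ that are odd under $\sigma$. Then $\beta$ is a coordinate at $P_+$, $\alpha$ is a coordinate at $P_-$, and $\alpha\beta=c$ at both points.

**The line bundles.** The frame $\sqrt{d\beta}$ defines a square root of the canonical bundle of $X$, and this bundle extends across a collar. In boundary coordinates $\xi$ mapping $X$ into the upper half-plane, the frames $\sqrt{d\xi}$ have transition functions that are real on $\partial X$. Reflection therefore extends the bundle to a square root $N$ of $K_Y$.

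Reflection also gives an antilinear involution $\psi\mapsto\psi^*$ on sections, covering $\tau$. If $\psi=f\sqrt{d\xi}$, then $\psi\psi^*=|f|^2d\xi$ along $\partial X$. At $P_-$ we use the frame $\sqrt{d\alpha}=(\sqrt{d\beta})^*$. Since $\sigma^*d\beta=-d\beta$, the map $\sigma$ lifts to $N$, compatibly with its action on $K_Y$. The lift multiplies each of these two frames by $\pm i$.

For $z\in\mathbb C$, put $e_z=e^{i(\alpha z+\beta\bar z)/2}$ near $P_\pm$. Let $N_z$ be the bundle whose sections are sections $\psi$ of $N$ away from $P_\pm$ such that $\psi/e_z$ is holomorphic at $P_\pm$. Its degree is $\operatorname{genus}(Y)-1$. Note that $\overline{e_z\circ\tau}=e_z\circ\sigma=1/e_z$.

If $\psi\in H^0(N_z)$, then $\psi\psi^*$ is a holomorphic one-form. Hence $\int_{\partial X}\psi\psi^*=0$, and so $\psi=0$. By Riemann–Roch, $N_z$ has unique meromorphic sections $\psi_1,\psi_2$, holomorphic away from $P_\pm$, with the following expansions:

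| | at $P_+$ | at $P_-$ |
|---|---|---|
| $\psi_1/e_z$ | $(\beta^{-1}+a_0(z)+O(\beta))\sqrt{d\beta}$ | $(A(z)+O(\alpha))\sqrt{d\alpha}$ |
| $\psi_2/e_z$ | $(B(z)+O(\beta))\sqrt{d\beta}$ | $(\alpha^{-1}+O(1))\sqrt{d\alpha}$ |

They are smooth in $z$, because the Cauchy–Riemann operators of $N_z$ form a smooth invertible family. Uniqueness gives $\psi_j(z+\gamma)=h_\gamma\psi_j(z)$. In particular, $a_0$, $A$ and $B$ are periodic.

**The equation.** Differentiate in $z$ and $\bar z$ and compare poles. Since $H^0(N_z)=0$, we obtain
$$\bar\partial\psi_1=\tfrac{ic}2A\psi_2,\qquad \partial\psi_2=\tfrac{ic}2B\psi_1.\tag{5}$$
The residue theorem on $X$ gives
$$2\pi i\bar A=\int_{\partial X}\psi_1\psi_1^*>0,\qquad 2\pi iB=\int_{\partial X}\psi_2\psi_2^*>0 .$$
The residue theorem on $Y$, applied to $\psi_1\,\sigma^*\psi_2$, gives $|A|=|B|$. Thus $cA=iU$ and $cB=-iU$ for a smooth periodic $U>0$, and (5) reads $D\psi=U\psi$.

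The constant term at $P_+$ in the first equation of (5) is $\frac i2+\bar\partial a_0=\frac i{2c}U^2$. Averaging gives $\langle U^2\rangle=c$, that is, $W(U)=4\pi t$.

Finally, each $k\in\partial\Omega_t$ equals $\beta(P)$ for some $P\in\bar X\setminus\{P_+\}$ with $w(P)=0$. Expand $(\psi_1,\psi_2)$ at $P$ in a fixed coordinate and frame. The first Taylor coefficient that is not identically zero in $z$ is a solution of type $k$. ∎

## 5. The spectral curve of a critical metric

In this section $\psi$ has type $k_0$, possibly zero, and
$$D\psi=U\psi,\qquad |\psi|^2=U=e^u>0 .$$
Put $c=\langle U^2\rangle$ and $t=W(U)/4\pi$, so that $\pi c=t|E|$.

By (4), $Q$ is constant and $\Delta u=4|Q|^2e^{-2u}-e^{2u}$. Hence
$$4|Q|^2\langle e^{-2u}\rangle=c,\qquad Q\ne0.\tag{6}$$
For every $\zeta\in\mathbb C^*$, the equation for $u$ is the compatibility condition of the system
$$\begin{aligned}\partial\varphi_1&=u_z\varphi_1+\zeta^{-1}Qe^{-u}\varphi_2,&\qquad\bar\partial\varphi_1&=-\tfrac12e^u\varphi_2,\\ \partial\varphi_2&=\tfrac12e^u\varphi_1,&\bar\partial\varphi_2&=u_{\bar z}\varphi_2-\zeta\bar Qe^{-u}\varphi_1.\end{aligned}\tag{$L_\zeta$}$$
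Every solution satisfies $D\varphi=U\varphi$. By (3), $\psi$ solves $(L_1)$. The map $J\varphi=(\bar\varphi_2,-\bar\varphi_1)$ sends solutions of $(L_\zeta)$ to solutions of $(L_{1/\bar\zeta})$.

A nonzero solution has $\varphi_1\not\equiv0$ and satisfies the eigenvalue equation $2e^{2u}\bar\partial(e^{-2u}\bar\partial\varphi_1)=\zeta\bar Q\varphi_1$. Therefore *nonzero solutions for distinct values of $\zeta$ are linearly independent.*

For $R_j=e^{-u}|\varphi_j|^2$, the system gives
$$\partial R_1=\zeta^{-1}Qe^{-2u}\bar\varphi_1\varphi_2-\tfrac12\varphi_1\bar\varphi_2,\qquad \partial R_2=\tfrac12\varphi_1\bar\varphi_2-\bar\zeta Qe^{-2u}\bar\varphi_1\varphi_2.\tag{7}$$
The monodromies $M_\gamma(\zeta)$ commute and lie in $SL_2(\mathbb C)$. For $|\zeta|=1$ they are unitary, since $R_1+R_2$ is then constant.

### Behaviour at $\zeta=0$

Put $\zeta=2Q\varepsilon^2$ and $\varphi_2/\varphi_1=\varepsilon e^us$. The system becomes
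$$\partial s=\frac{1-s^2}{2\varepsilon}-2u_zs,\qquad \bar\partial s=\varepsilon\big(\tfrac12e^{2u}s^2-2|Q|^2e^{-2u}\big).\tag{8}$$
There is $\delta>0$ such that, for each $\varepsilon\ne0$, some $\gamma$ among two fixed generators of $\Gamma$ and their negatives has $\operatorname{Re}(\gamma/\varepsilon)\ge\delta/|\varepsilon|$. Take $C$ large and then $|\varepsilon|$ small. The flow of (8) in direction $\gamma$ then points strictly into the disc $|s-1|\le C|\varepsilon|$.

So at every base point, the Möbius map $M_\gamma$ has exactly one fixed point in this disc, and it is attracting. It is a simple eigenline, hence a common eigenline of all monodromies. This gives a periodic solution $s(z,\varepsilon)$ of (8), holomorphic in $\varepsilon$. The singularity at $\varepsilon=0$ is removable, and (8) yields
$$s=1-2u_z\varepsilon+O(\varepsilon^2).\tag{9}$$
Integrating $d\log\varphi_1$, we find that the multiplier (2) of this eigenline has
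$$\alpha=-i\langle s\rangle/\varepsilon,\qquad \beta=i\varepsilon\langle e^{2u}s\rangle .\tag{10}$$
The other eigenline corresponds to $-\varepsilon$.

### The half-curve

Choose $\gamma$ with $(\operatorname{tr}M_\gamma)^2\not\equiv4$. Let $\Sigma$ be the normalization of the curve $y^2=(\operatorname{tr}M_\gamma(\zeta))^2-4$ over $\mathbb C^*$, with sheet involution $\sigma$. The common eigenlines and their multipliers $h$ are holomorphic on $\Sigma$, and $h\circ\sigma=h^{-1}$. We add a branch point $P_+$ at $\varepsilon=0$. By (10), $\beta$ is a coordinate there, and $\alpha=c/\beta+O(\beta)$.

From now on, $X$ denotes the part of this curve over $|\zeta|<1$. It is connected, since it is branched at $P_+$. On the unit circle the discriminant is nonpositive, so its zeros have even order and there are no branch points. Thus $\bar X$ is a compact bordered surface.

The map $\beta:\bar X\to E$ is nonconstant and holomorphic near $\bar X$. We have $w=0$ on $\partial X$, and $k_0\in\beta(\partial X)$.

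**Lemma 5.** *If $P\in X$ and $k=\beta(P)\ne0$, then $\lambda_1(U,k)\le1$. The inequality is strict if $w(P)\ne0$.*

*Proof.* Let $\varphi$ span the eigenline at $P$, and put $R=|\zeta|^2R_1+R_2>0$. By (7), $\partial R=\frac12(1-|\zeta|^2)\varphi_1\bar\varphi_2$. Hence
$$\Delta R=(1-|\zeta|^2)\,U\,(|\varphi_1|^2-|\varphi_2|^2).$$
The function $f=e^{iwz/2}\varphi_1$ has type $k$. The weight $\omega=|e^{iwz/2}|^2$ satisfies $\Delta\omega=|w|^2\omega$, and $\omega\nabla R-R\nabla\omega$ is periodic. Green's formula gives
$$\int_TU|f|^2-\int_T\frac{4|\bar\partial f|^2}{U}=\int_T\omega U(|\varphi_1|^2-|\varphi_2|^2)=\frac{|w|^2}{1-|\zeta|^2}\int_T\omega R .$$
For $k\ne0$, the operator $D$ is invertible and has symmetric spectrum. So $\lambda_1^2$ is the minimum of $\int U^{-1}|D\phi|^2\big/\int U|\phi|^2$. Take $\phi=(f,0)$. ∎

Let $O=\beta(X)$, a connected open set containing $0$. Let $m(k)$ be the number of preimages of $k$ in $X$, counted with multiplicity. It is bounded.

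**Lemma 6.** *There is a real function $V$, continuous on $E\setminus\{0\}$ and zero outside $O$, with*
$$\partial\bar\partial V=m-t|E|\delta_0 .$$
*In particular, $\int_Em=t|E|$.*

*Proof.* The form $\vartheta=w\,d\beta+\bar w\,d\bar\beta$ on $\bar X\setminus\{P_+\}$ is closed and $\sigma$-invariant, and it vanishes on $\partial X$. For any cycle $C$, the cycle $C+\sigma C$ is the preimage of a cycle in the punctured disc. It is therefore homologous to a multiple of $\partial X$, and so $\int_C\vartheta=0$.

Write $\vartheta=dp$. The function $p$ is $\sigma$-invariant, and $\sigma$ acts transitively on the boundary components. So we may assume $p=0$ on $\partial X$. In the coordinate $\beta$ we have $\partial\bar\partial p=1$. Near $P_+$, the function $p+c\log|\beta|^2$ is smooth.

Define $V(k)=\sum p(P)$, summing over the preimages of $k$ in $X$ with multiplicity. This is continuous off $0$, because $p$ vanishes on $\partial X$. For a test function $f$ on $E$, apply Green's formula on $X$ to $p$ and $f\circ\beta$. Both $p$ and $dp$ vanish on $\partial X$, so
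$$\int_EV\,\partial\bar\partial f=\int_Emf-\pi cf(0).\qquad∎$$

## 6. Proof of Theorem A

**Proposition 7.** *Let $k_0\ne0$, and let $U$ be a minimizer with $\lambda_1(U,k_0)=1$ and $t=W(U)/4\pi\le1$. Then $k_0\notin O$ and $t_{k_0}\le t$. If also $k_0\notin\Omega_t$, then $\beta$ is injective on $X$, $V=v_t$, and $\Omega_t\subset O\subset\overline{\Omega_t}$.*

*Proof.* Section 5 applies by Lemma 2(b).

**Step 1: the Plücker argument.** Suppose $k_0=\beta(P)$ with $P\in X$. By Lemma 5, $w(P)=0$. Let $\varphi_P$ and $\varphi_{\sigma P}$ span the eigenlines at $P$ and $\sigma P$. Then
$$\varphi_P,\qquad \psi,\qquad J\varphi_{\sigma P}$$
all have type $k_0$. Their spectral parameters $\zeta(P)$, $1$ and $1/\overline{\zeta(P)}$ are distinct, so they are independent. Some nontrivial combination vanishes at $z=0$. Lemma 1 gives $W(U)>4\pi$, a contradiction. Hence $k_0\notin O$, and so $k_0\in\partial O$.

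**Step 2: comparison.** The function $d=v_t-V$ satisfies $\partial\bar\partial d=\mathbf 1_{\Omega_t}-m$. It is therefore $C^1$ on $E$ and superharmonic on $O$. Outside $O$ it equals $v_t\ge0$. By the minimum principle, $d\ge0$ on $E$.

If $k_0\in\Omega_t$, then $t_{k_0}\le t$ and we are done. Otherwise $d(k_0)=0$, and hence $\nabla d(k_0)=0$.

The set $O$ contains a disc with $k_0$ on its boundary. Indeed, near a preimage of $k_0$ on the smooth curve $\partial X$, we have $\beta=k_0+\xi^n$ in a suitable coordinate $\xi$. The claim is clear for $n=1$. For $n\ge2$, the image of $X$ contains a small sector of opening greater than $\pi$.

Hopf's lemma and the strong minimum principle now give $d=0$ on $O$. Thus $m=\mathbf 1_{\Omega_t}=1$ almost everywhere on $O$. Since $\beta$ is open, it is injective on $X$, and $O\subset\overline{\Omega_t}$.

As $\int m=|\Omega_t|$, we get $m=\mathbf 1_{\Omega_t}$ almost everywhere on $E$. So $d$ is harmonic and vanishes identically. Since $V=0$ outside $O$, this gives $\Omega_t\subset O$. Finally $k_0\in\overline{\Omega_t}$, and Lemma 3(b) gives $t_{k_0}\le t$. ∎

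*Proof of Theorem A.* Suppose $t_k<1$. Lemma 3(c) and Proposition 4 give $\Lambda(k)^2\le4\pi t_k<4\pi$. A minimizer exists by Lemma 2(c), and Proposition 7 gives the reverse inequality.

By Lemma 3(a), the remaining points are the finitely many zeros of $g$. At such a point, continuity gives $\Lambda(k)^2\le4\pi$. Strict inequality would give $t_k<1$, by Lemma 2(c) and Proposition 7. So $\Lambda(k)^2=4\pi$.

Suppose a minimizer existed at such a point. Proposition 7 applies with $t=1$ and $k\notin\Omega_1$. So $V=g$, and $\beta$ is injective on $X$. Injectivity and openness imply $\beta(\partial X)\cap O=\emptyset$. Then $g$ vanishes on the infinite set $\beta(\partial X)$, a contradiction. ∎

## 7. Proof of Theorem B

The lattices $\Gamma$ and $\Gamma^*$ are similar. Normalize $\Gamma^*=\mathbb Z+\mathbb Z(a+ib)$, so that $|E|=b$ and $|T|=4\pi^2/b$. The flat metric $U=1$ has $\lambda_1=1$. Hence $\Lambda(0)^2\le4\pi^2/b$.

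### 7.1. The case $b\ge\pi$

By Lemma 2(c), it suffices to show that every minimizer is constant. Let $U$ be a minimizer with $\lambda_1(U,0)=1$, and apply Section 5 with $k_0=0$. Then $c\le1$ and $W(U)\le4\pi$. Let $Z\subset E$ be the annulus
$$1.12<\operatorname{Im}k<b-1.12 .$$

**Step 1: $\beta(\partial X)$ avoids $Z$.** Lift the circle $\zeta=e^{i\theta}$, $0\le\theta\le2\pi$, to $\partial X$. Lift its image under $\beta$ to a path $k(\theta)$ in $\mathbb C$. Since $\psi$ and $J\psi$ are periodic, the monodromy at $\zeta=1$ is trivial. So we may take $k(0)=0$, and then $k(2\pi)\in\Gamma^*$. The paths $\pm k(\theta)$ cover $\beta(\partial X)$.

Choose solutions $\varphi$ of type $k(\theta)$, smooth in $\theta$, with $|\varphi|^2=U$. A dot denotes $d/d\theta$. Put $n=2e^{-u}\varphi_1\bar\varphi_2$, so that $|n|\le1$. The function $H=e^{-u}(\dot\varphi,\varphi)$ satisfies
$$H(z+\gamma)-H(z)=i\,\dot k\cdot\gamma,\qquad \bar\partial H=-\tfrac i2\zeta\bar Qe^{-u}n .$$
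The second identity follows by differentiating $(L_\zeta)$ and using unitarity. Averaging it, and averaging the second equation of (7), gives
$$\dot k=-\zeta\bar Q\langle e^{-u}n\rangle=-\tfrac12\langle e^u\bar n\rangle.\tag{11}$$
Combining the two expressions,
$$\operatorname{Im}\dot k=\tfrac14\operatorname{Im}\big\langle n\,(e^u-2\zeta\bar Qe^{-u})\big\rangle .$$
By Cauchy–Schwarz and (6), $|\operatorname{Im}\dot k|^2\le\frac1{16}\big(2c-4\operatorname{Re}(\zeta\bar Q)\big)$. Therefore
$$\int_0^{2\pi}|\operatorname{Im}\dot k|\,d\theta\le\pi\sqrt{c/2}\le\pi/\sqrt2<b .$$
This forces $\operatorname{Im}k(2\pi)=0$. It then follows that $|\operatorname{Im}k(\theta)|\le\pi/(2\sqrt2)<1.12$ for all $\theta$.

**Step 2: the minima of $g$ lie in $Z$.** Put $y=\operatorname{Im}k\in[0,b]$ and $q=e^{2\pi i(a+ib)}$. Up to an additive constant, $g$ is given by the classical formula
$$\tilde g=2\Big(y-\frac b2\Big)^2-\frac{2b}\pi\sum_{j\ge0}\Big(\log|1-q^je^{2\pi ik}|+\log|1-q^{j+1}e^{-2\pi ik}|\Big).$$
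Its mean on the circle $y=b/2$ is zero, so $\min\tilde g\le0$. For $0\le y\le1.12$, the bound $\log|1-x|\le|x|$ gives
$$\tilde g\ge2\Big(\frac b2-y\Big)^2-\frac{2b}{\pi}\,\frac{e^{-2\pi y}+e^{-2\pi(b-y)}}{1-e^{-2\pi b}}\ge2\Big(\frac b2-y\Big)^2-be^{-2\pi y}.$$

The right side is positive. Indeed, $(b/2-y)^2/b$ increases with $b$, so it suffices to take $b=\pi$. The logarithm of $2(\pi/2-y)^2e^{2\pi y}/\pi$ is concave in $y$, and it is positive at $y=0$ and at $y=1.12$. Since $g$ is even, the claim follows.

**Step 3: $O$ avoids $Z$.** Let $k_*\in Z$ be a minimum point of $g$. Theorem A, including non-attainment, gives $\lambda_1(U,k_*)^2W(U)>4\pi$. Thus $\lambda_1(U,k_*)>1$, and Lemma 5 gives $k_*\notin O$. Since $\partial O\subset\beta(\partial X)$ avoids the connected set $Z$, we conclude that $O\cap Z=\emptyset$.

**Step 4: $U$ is constant.** We can now choose $(\alpha,\beta)$ on $\bar X$ with $|\operatorname{Im}\beta|\le1.12$. The remaining ambiguity is $(\kappa,\kappa)$ with $\kappa\in\mathbb Z$. So $f=(\beta-\alpha)/2i$ is single-valued and odd under $\sigma$. It is real on $\partial X$, and its only pole is a simple pole at $P_+$. Hence it extends to a function of degree two on the double of $\bar X$.

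The function $f$ vanishes at both points over $\zeta=1$, so it has no other zero. Being odd, it would vanish at any fixed point of $\sigma$ in $X\setminus\{P_+\}$. So there is no such point, and $X$ is a disc.

Lift $\beta$ to $\mathbb C$ with $\beta(P_+)=0$. Then $\alpha\beta$ is holomorphic on $\bar X$ and real on $\partial X$, so it equals $c$. Thus $|\beta|=\sqrt c$ on $\partial X$. Since $\beta$ is odd, the path $k(\theta)$ runs along a circle of radius $\sqrt c$ between antipodal points. Its length is therefore at least $\pi\sqrt c$.

By (11), its length is at most $\pi\langle U\rangle$. Hence $\langle U\rangle^2\ge\langle U^2\rangle$, and $U$ is constant.

### 7.2. The case $b<\pi$

We first show that *a conformal class admitting a minimizer is never a local minimum point of $\Lambda(0)$.*

Let $\psi$ be as in Lemma 2(b). For small $\nu\in\mathbb C$, replace $\bar\partial$ and $\partial$ by $\bar\partial+\nu\partial$ and $\partial+\bar\nu\bar\partial$. This gives the Dirac operator $D+D'$ of a nearby flat torus, whose area form differs by a factor $1+O(|\nu|^2)$. Integration by parts gives $\int(D'\psi,\psi)=-2|T|\operatorname{Re}(\nu Q)$.

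Since $|D\psi|^{-2/3}D\psi=\psi$, the relative first variation of the denominator of $\mathcal F$ is twice that of its numerator. Therefore
$$\mathcal F_\nu(\psi)=\mathcal F(\psi)\Big(1+\frac2c\operatorname{Re}(\nu Q)+O(|\nu|^2)\Big).$$
Because $Q\neq0$, Lemma 2(a) proves the claim.

The conformal classes with $b\le\pi$ form a compact set. On it, $\Lambda(0)$ is continuous and at most $2\sqrt\pi$ [AGHM]. By Section 7.1, it equals $2\sqrt\pi$ where $b=\pi$. A smaller minimum would occur at a class with $b<\pi$, and that class would admit a minimizer by Lemma 2(c). This contradicts the claim.

Hence $\Lambda(0)=2\sqrt\pi$ for all $b\le\pi$. Every class with $b<\pi$ is then a local minimum point, so it has no minimizer. ∎

## 8. Proof of Theorem C

Let $U$ be a minimizer for $k\ne0$, with $\lambda_1=1$. By Theorem A and Lemma 3(c), $t=t_k<1$ and $k\notin\Omega_t$. So all conclusions of Proposition 7 hold.

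Let $j$ be the number of fixed points of $\sigma$ in $X\setminus\{P_+\}$. Since $\beta$ is injective, $j$ is at most the number of nonzero half-periods in $O$.

**Lemma 8.** *The values of $u_z$ lie in a real subspace of $\mathbb C$ of dimension at most $j$.*

*Proof.* Fix a base point $z$. Let $I(P)$ be the matrix acting by $1$ on the eigenline at $P$ and by $-1$ on the eigenline at $\sigma P$. It is meromorphic in $P$, and
$$I=\frac{M_\gamma-M_\gamma^{-1}}{h_\gamma-h_\gamma^{-1}}$$
for every $\gamma$ whose denominator is not identically zero. On $\partial X$ it is a Hermitian involution, so it has no pole there.

At a pole $P\in X\setminus\{P_+\}$, all $h_\gamma(P)$ equal $\pm1$. Then $\beta(\sigma P)=\beta(P)$, so $\sigma P=P$. Since $d\beta\ne0$, some denominator has a simple zero at $P$. So the pole is simple, and it is cancelled by the zero of $d\zeta$.

Near $P_+$, (9) gives
$$-I_{11}=\frac{s(z,\varepsilon)-s(z,-\varepsilon)}{s(z,\varepsilon)+s(z,-\varepsilon)}=-2u_z\varepsilon+O(\varepsilon^3).$$
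Thus $-I_{11}\,d\zeta/(i\zeta)$ is holomorphic on $\bar X$, real along $\partial X$, and equal to $4iu_z\,d\varepsilon$ at $P_+$. The holomorphic forms that are real along $\partial X$ make up a real vector space whose dimension is the genus of the double. By Riemann–Hurwitz, this genus is $j$. ∎

**Part 1.** If $r\le r_0$, then $t_k=\pi r^2/|E|<1$ and $\Omega_{t_k}$ is a disc. The interior of its closure contains no nonzero half-period. So minimizers exist and have $j=0$, and they are constant by Lemma 8.

Conversely, a constant minimizer has $U=r$ and $s\equiv1$. By (10), $\beta$ is then the projection to $E$ of the disc of radius $r$. Injectivity forces $r\le r_0$.

**Part 3.** Let $\Gamma=\ell_1\mathbb Z+i\ell_2\mathbb Z$. The heat kernel of $E$ is a product of two circle heat kernels, each strictly smallest at the antipodal point. Integrating in time shows that the only minimum point of $g$ is $k_3=\pi/\ell_1+i\pi/\ell_2$. Now apply Theorem A.

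**Part 2.** Let $\ell_1>\ell_2$ and $k=i\pi/\ell_2$. Since $k\neq k_3$, a minimizer $U$ exists. It is nonconstant by Part 1. Neither $k$ nor $k_3$ lies in $O$, so $j\le1$. By Lemma 8, $U$ is invariant under translations in one direction. Since $U$ is nonconstant, this is the direction of some $\gamma\in\Gamma$.

These translations commute with $(L_\zeta)$ and preserve the eigenlines. Hence $h_\gamma$ has a single-valued logarithm on $X\setminus\{P_+\}$. By Lemma 3, $O$ contains the closed disc of radius $r_0=\pi/\ell_1$, and so it contains a horizontal closed geodesic avoiding $0$. Along that geodesic, $\log h_\gamma$ changes by $2\pi i\operatorname{Re}\gamma/\ell_1$. So $\gamma$ is vertical, and $U=U(x)$ for $z=x+iy$.

By Lemma 1, the first eigenspace is spanned by $\psi$ and $J\psi$. Replacing $\psi$ by a unit combination of them only rotates the associated surface. So we may assume $\psi=e^{i\eta y}f(x)$, where $\eta\ne0$ by antiperiodicity, and
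$$f_1'=\eta f_1-Uf_2,\qquad f_2'=Uf_1-\eta f_2 .$$
This system is real. Its periodic solutions form a line, because $J\psi$ has frequency $-\eta$. So we may take $f$ real.

The associated surface of mean curvature one is given by the Weierstrass formulas
$$d(x_1+ix_2)=\psi_1^2\,dz-\psi_2^2\,d\bar z,\qquad dx_3=2\operatorname{Re}(\psi_1\bar\psi_2\,dz).$$
Up to translation, $x_1+ix_2=e^{2i\eta y}U(x)/2\eta$ and $x_3=x_3(x)$. So it is a Delaunay surface. It is not a cylinder, because $U$ is nonconstant, and it is not a sphere, because $Q\ne0$.

Its Gauss map $T\to S^2$ has degree zero and total area $\int_T|\Delta u|\le2W(U)<8\pi$. A surjective map of degree zero has area at least $8\pi$, so this Gauss map is not surjective. This excludes nodoids, and the surface is an unduloid. ∎
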